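\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\NP}{\cc{NP}}
\newcommand{\PH}{\cc{PH}}
\newcommand{\BPP}{\cc{BPP}}
\newcommand{\BQP}{\cc{BQP}}
\newcommand{\QMA}{\cc{QMA}}
\newcommand{\G}{\cc{G}}
\newcommand{\dt}{\cc{DT}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\capd}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}

\title{Oracles for Which BQP Contains Exactly $k$ Levels\\ of the Polynomial Hierarchy}
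\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $\NP\subseteq\BPP$, then the whole polynomial hierarchy is in $\BPP$. Fortnow asked in 2005 whether the same holds for $\BQP$. We show that it fails relative to an oracle. More generally, we prove a conjecture of Aaronson, Ingram, and Kretschmer (CCC, 2022): for every $k$, there is an oracle relative to which $\BQP$ contains $\Sigma_k$ but not $\Sigma_{k+1}$.

The proof uses the principle behind Kumar's switching lemma for $\cc{GC}^0$ (CCC, 2023), that a long list of circuits with few true entries behaves like a single gate. With it we show that an oracle can store the answers to all $\Sigma_k$ queries about itself and remain insensitive to a planted $\Sigma_{k+1}$ witness. For each $k$, the following hold relative to one oracle:
\begin{itemize}
\item $\Sigma_k\subseteq\BQP$, even if the $k$ quantifiers may count witnesses up to a quasipolynomial bound.
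\item Some language in $\Sigma_{k+1}\cap\Pi_{k+1}$ requires quantum time $2^{n^{\Omega(1)}}$.
\item $\Pi_{k+1}\not\subseteq\QMA$.
\item The polynomial hierarchy is infinite.
\end{itemize}
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

A basic fact about randomized computation is that $\NP\subseteq\BPP$ implies $\PH\subseteq\BPP$ \cite{Zac88}. One replaces the innermost quantifier by a randomized algorithm and fixes its random string. The next quantifier then ranges over a deterministic predicate, and the argument repeats. A quantum algorithm has no random string to fix. This led Fortnow \cite{For05} to ask whether $\NP\subseteq\BQP$ implies $\PH\subseteq\BQP$.

The classical proof relativizes, so the first thing to decide is whether the quantum statement holds relative to every oracle. The tools for such questions came from the theorem of Raz and Tal \cite{RT22} that a version of Aaronson's Forrelation problem \cite{Aar10} separates $\BQP$ from $\PH$. Building on it, Aaronson, Ingram, and Kretschmer \cite{AIK22} gave an oracle with $\NP^{\BQP}\not\subseteq\BQP^{\PH}$, which blocks the obvious induction. They also gave an oracle where $\BQP=\cc{P}^{\#\cc{P}}$ and $\PH$ is infinite, and proved $\Sigma_{k+1}\not\subseteq\BQP^{\Sigma_k}$ relative to a random oracle. These results do not put part of the hierarchy inside $\BQP$ while keeping the rest out. They conjectured that this can be done at every level.

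Later work used Forrelation to build quantum cryptography in worlds where $\cc{P}=\NP$ \cite{KQST23,KQT25}, and developed switching lemmas for quantum hierarchies \cite{AB24,Wan26}. We know of no earlier proof of the conjecture, even for $k=1$.

The difficulty is self-reference. To put $\NP$ in $\BQP$, the oracle must store the answers to $\NP$ queries, including queries about the stored answers. Planting a single witness changes some answers, and hence the way they are stored, and hence further answers. We have to show that this cascade stays small. We do so with the following gates.

\begin{defn}[$\G(\kappa)$ gates \cite{Kum23}]
A Boolean function of any fan-in is a $\G(\kappa)$ gate if it is constant on the inputs with at least $\kappa$ ones (an \emph{orlike} gate), or constant on the inputs with at least $\kappa$ zeros (an \emph{andlike} gate).
\end{defn}

Examples are $\cc{AND}$, $\cc{OR}$, the test for having at least $\kappa$ ones, and any function of at most $\kappa$ bits. Kumar showed that these gates simplify under random restrictions almost as well as $\cc{AND}$ and $\cc{OR}$. His decision tree scans the inputs of a gate and stops once it has counted $\kappa$ true ones. Since the gate is arbitrary below that count, this says that \emph{the identities of the true inputs}, when there are few, form a simple function of the variables. We apply this to the list of planted witnesses that a query would notice.

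\subsection{Our Results}

\begin{thm}\label{thm:basic}
For every $k\ge1$, there is an oracle relative to which $\Sigma_k\subseteq\BQP$ and $\Sigma_{k+1}\cap\Pi_{k+1}\not\subseteq\BQP$. In particular, there is an oracle relative to which $\NP\subseteq\BQP$ and $\PH\not\subseteq\BQP$.
\end{thm}

The conjecture asks only for $\Sigma_{k+1}\not\subseteq\BQP$. There is little room below $\Sigma_{k+1}\cap\Pi_{k+1}$, because $\Sigma_k\subseteq\BQP$ implies $\BPP^{\Sigma_k}\subseteq\BQP$ relative to every oracle.

We prove a stronger statement. Fix $c\ge1$. Let $\Gamma_d$ be defined like $\Sigma_d$, except that each quantifier may count its witnesses up to $2^{O(\log^c n)}$ and test the count. Such hierarchies were considered by Grewal and Kumar \cite{GK24}. Section~\ref{sec:models} defines $\Gamma_d^O$ and a language $K_d^O$ that is hard for it.

\begin{thm}[Main Theorem]\label{thm:main}
For all $k,c\ge1$ there is an oracle $O$ such that $\Gamma_k^O\subseteq\BQP^O$, and for every $d\ge k$ there is an $\eps>0$ for which the following hold, even when the algorithms may query both $O$ and $K_d^O$.
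\begin{enumerate}
\item Some language in $\Sigma_{d+1}^O\cap\Pi_{d+1}^O$ has no bounded-error quantum algorithm running in time $O(2^{n^\eps})$.
\item Some language in $\Pi_{d+1}^O$ has no quantum Merlin--Arthur verifier running in time $O(2^{n^\eps})$.
\end{enumerate}
\end{thm}

Taking $d=k$ gives Theorem~\ref{thm:basic}. Letting $d$ vary shows that $\PH^O$ is infinite.

The second item limits quantum Karp--Lipton theorems. Aaronson and Drucker \cite{AD14} showed that $\NP\subseteq\BQP/\cc{qpoly}$ implies $\Pi_2\subseteq\QMA^{\cc{PromiseQMA}}$. No relativizing argument can improve the conclusion to $\Pi_2\subseteq\QMA$, even from the stronger hypothesis $\NP\subseteq\BQP$.

\section{Overview of the Proof}

We describe the case $k=1$. The oracle has two parts. The \emph{puzzles} are instances of an $\cc{OR}$ of $\cc{AND}$s, which define a $\Sigma_2$ language. The \emph{code} has a region for each $\NP$ query $q$, holding one of two strings $R_q^0,R_q^1$ according to the answer. The string $R_q^0$ is uniformly random and $R_q^1$ is forrelated, so a quantum machine can read the answer. The region for $q$ lies at length more than $|q|^2$, and the code is therefore built in layers, each describing the ones below it.

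For the lower bound we want oracles $O_0,O_1,\dots,O_N$, with $N=2^n$. The puzzle should have no witness in $O_0$ and a witness in every other $O_i$. Each oracle bit should differ from its value in $O_0$ for only a few $i$. A quantum machine cannot tell $O_0$ from a typical $O_i$ in such a family \cite{BBBV97}. We call the family a \emph{star}.

\subsection{The Extension Lemma}

Block restrictions give a star $X_0,\dots,X_N$ of puzzle instances on which every $\NP$ query changes for few $i$. We need this property to survive when a layer of code is appended.

Suppose for now that \emph{both} $R_q^0$ and $R_q^1$ are uniform. The new layer is then a uniform string $Y$ in $O_0$, and it is $Y\oplus V_i$ in $O_i$. Each coordinate is nonzero in only a few $V_i$. For a query $C$, define
\[
h_i(Y)=C(X_i,Y)\oplus C(X_0,Y).
\]
By induction, the vector $(h_1(Y),\dots,h_N(Y))$ has few ones. But what we need is that few of the values $h_i(Y\oplus V_i)$ are one, and here each entry is evaluated at a different point. It does not help that each $h_i$ has low sensitivity, since $V_i$ could be one of the few directions to which $h_i$ is sensitive.

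The solution is to treat the whole vector as one object. Record the positions of its ones if there are few, and record $\bot$ otherwise. This record is short, and each of its bits is a $\G(\kappa)$ gate applied to the $h_i$. By Kumar's switching lemma, the record has low sensitivity. So for all but a few $i$, the \emph{entire vector} is the same at $Y\oplus V_i$ as at $Y$, and in particular so is its $i$th entry.

\subsubsection{Comparison to \cite{AIK22}}

Storing answers recursively in Forrelation instances is due to Aaronson, Ingram, and Kretschmer, who suggested such an oracle for their conjecture. They also introduced the combination of sensitivity tail bounds with the hybrid argument of \cite{BBBV97}. Their separation of $\NP^{\BQP}$ from $\BQP^{\PH}$ hides the hard problem from $\PH$ altogether. Here the hard problem belongs to $\PH$, and the code depends on it. Two steps are new.
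\begin{itemize}
\item The extension lemma controls this dependence through all layers of the code.
\item We apply the theorem of Raz and Tal to the event that a star is good. We cannot apply it to the quantum machine, which can read the code. But the event does not mention the machine, and a shallow circuit can test it.
\end{itemize}

\subsection{Putting It All Together}

\begin{enumerate}
\item Construct a star of puzzles on which every query changes for few $i$ (Theorem~\ref{thm:base}).
\item Append the layers of code one at a time, using uniform strings (Lemma~\ref{lem:ext}).
\item Replace each $R_q^1$ by a forrelated string, which barely changes the probability that the star is good (Theorem~\ref{thm:stage}).
\item Diagonalize, using one star for each machine.
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}

Logarithms are in base 2. We identify an oracle with its characteristic function, and identify bits with $\pm1$ when taking Fourier coefficients. We write $\dt(f)$ for decision tree depth and $L_{1,2}(f)=\sum_{|S|=2}|\widehat f(S)|$. The \emph{sensitivity} of $f$ at $x$ is the number of coordinates whose flip changes $f(x)$.

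\subsection{Models of Computation}\label{sec:models}

\subsubsection*{Circuits}

The size of a circuit is its number of gates plus its number of wires.

\begin{defn}
$\calG(D,t)$ is the class of functions computed by circuits of $\G(t)$ gates, of depth at most $D$ and size at most $2^t$, whose inputs are literals or constants. $\calQ_d(t)$ is defined in the same way with depth at most $d$, except that the inputs are decision trees of depth at most $t$.
\end{defn}

Both classes grow with their parameters and are closed under fixing variables. Writing each tree as a DNF shows that
\begin{equation}\label{eq:QinG}
\calQ_d(t)\subseteq\calG(d+2,3t)\qquad(t\ge3).
\end{equation}

\subsubsection*{Oracle Machines}

Let $\kappa(\ell)=2^{\lceil\log\ell\rceil^c}$. On input $x$, a \emph{bounded counting quantifier} counts the strings $y$ of a given polynomial length for which a predicate has a prescribed truth value. It stops counting at $\kappa(p(|x|))$, for a polynomial $p$, and applies an oracle-free polynomial-time test to $x$ and the result. The class $\Gamma_d^O$ consists of the languages defined by $d$ nested quantifiers of this kind followed by a $\cc{P}^O$ predicate. It contains $\Sigma_d^O$ and $\Pi_d^O$.

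Read a nonempty string $q$ of length $\ell$ as such a definition, an input, and padding. Cut off all witness lengths and running times at $\ell$, and all counts at $\kappa(\ell)$. The standard translation \cite{FSS84} turns $q$ into a circuit $C_q^d$ over the oracle bits; malformed strings give the constant 0. This circuit reads only strings of length at most $\ell$, and
\begin{equation}\label{eq:Cq}
C_q^d\in\calQ_d(t)\quad\text{whenever } t\ge\max\{\kappa(\ell),\,d\ell+2\}.
\end{equation}
Let $K_d^O=\{q:C_q^d(O)=1\}$. By padding, every language in $\Gamma_d^O$ reduces to $K_d^O$ in polynomial time.

Quantum algorithms and verifiers are uniform families of oracle circuits over a fixed finite gate set, so there are countably many.

\subsection{Random Restrictions}

A restriction $\rho\sim R_p$ leaves each variable free with probability $p$ and otherwise fixes it to a uniform bit, independently. A \emph{term} is a conjunction of literals on distinct variables, and its \emph{width} is the number of literals. We use two results of Kumar.

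\begin{thm}[{\cite[Theorem 4.1]{Kum23}}]\label{thm:kumar}
If $f$ is an orlike $\G(\kappa)$ gate applied to terms of width at most $w$, then $\Pr_{\rho\sim R_p}[\dt(f|_\rho)\ge s]\le(20pw)^s2^\kappa$.
\end{thm}

\begin{lem}[{\cite[Lemma 4.9]{Kum23}}]\label{lem:collapse}
A $\G(\kappa)$ gate applied to decision trees of depth at most $w$ can be written as an orlike $\G(\kappa)$ gate applied to terms of width at most $w$.
\end{lem}

For the lemma, first complement the trees if the gate is andlike. Then replace each tree by the terms for its accepting paths. An input follows only one path of each tree, so the number of true terms equals the number of accepting trees.

The next corollary is a routine consequence, in the style of \cite{Tal17,Kum23}. We prove it in Appendix~\ref{apx:cor} because we need the dependence on the depth.

\begin{cor}\label{cor:sens}
Let $D,t\ge1$ and $f\in\calG(D,t)$. Then:
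\begin{enumerate}
\item the sensitivity of $f$ at a uniform input exceeds $(160t)^{D+1}$ with probability at most $2^{-t}$;
\item $L_{1,2}(f)\le(160t)^{2D+2}$.
\end{enumerate}
\end{cor}

\subsection{Forrelation and Quantum Queries}

Let $m\ge2$ be a power of two, and let $H$ be the symmetric $m\times m$ Hadamard matrix with entries $\pm1/\sqrt m$. For $x,y\in\{\pm1\}^m$, let $\Phi(x,y)=x^{\top}Hy/m\in[-1,1]$. With $O(1)$ queries to $(x,y)$ and $\mathrm{poly}(\log m)$ gates, a quantum algorithm can accept with probability $(1+\Phi(x,y))/2$ \cite{AA18}. Put $\eta_m=1/(8\ln(8m))$.

The following is the theorem of Raz and Tal in the form given by Wu; see also \cite{CHLT19}. Appendix~\ref{apx:forr} reproduces the short proof with our constants.

\begin{thm}[\cite{RT22,Wu22}]\label{thm:forr}
There is a distribution $\calF_m$ on $\{\pm1\}^{2m}$ such that:
\begin{enumerate}
\item $\E_{\calF_m}[\Phi]\ge\eta_m/2$;
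\item if every restriction of $f:\{\pm1\}^{2m}\to\bits$ has $L_{1,2}\le\lambda$, then the expectations of $f$ under $\calF_m$ and under the uniform distribution differ by at most $\lambda/\sqrt m$.
\end{enumerate}
\end{thm}

\begin{lem}[Hybrid argument \cite{BBBV97}]\label{lem:bbbv}
Let $z_0,z_1,\dots,z_J$ be oracles such that each position differs from its value in $z_0$ in at most $r$ of them. Consider a quantum algorithm that makes at most $T$ queries, started in any fixed state. For some $i\ge1$, its acceptance probabilities on $z_0$ and $z_i$ differ by at most $4T\sqrt{r/J}$.
\end{lem}

\section{Stability Theorems for Stars}

Throughout this section, $d\ge1$ and $t\ge3$.

\begin{defn}
A \emph{star} is a tuple $X=(X_0,\dots,X_N)$ of strings of equal length. A function $C$ \emph{flips} at $i$ if $C(X_i)\ne C(X_0)$. A random star is \emph{$(r,\delta)$-stable} if, for every fixed $C\in\calQ_d(t)$, the probability that $C$ flips at more than $r$ indices is at most $\delta$.
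\end{defn}

\subsection{A Stable Star of Puzzles}

We first carry Kumar's counter over to block restrictions of the kind used by H\aa stad \cite{Has86}, with the identification of variables used in \cite{HRST17}. The proof is an encoding argument in the manner of Razborov \cite{Raz95}.

Suppose the variables are partitioned into blocks. There is a \emph{mark} $u_y$ for each variable $y$ and a mark $a_b$ for each block $b$. Let $\pi$ be a random set containing each mark independently with probability $\theta$. It defines the following substitution for a variable $y$ in block $b$, where $z_b$ is a new variable:
\[
y\mapsto\begin{cases}1&\text{if }u_y\notin\pi,\\ 0&\text{if }u_y\in\pi\text{ and }a_b\notin\pi,\\ z_b&\text{if }u_y\in\pi\text{ and }a_b\in\pi.\end{cases}
\]
In the last case we call $y$ \emph{free}. We write $f|_\pi$ for the resulting function of the $z_b$.

\begin{lem}[Block Switching Lemma]\label{lem:block}
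Let $f$ be a $\G(\kappa)$ gate applied to decision trees of depth at most $w$, where $w\ge1$ and $32\theta w\le1$. Then for all $s\ge1$,
\[
\Pr_\pi[\dt(f|_\pi)\ge s]\le2^{\kappa+2-s}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:collapse}, assume that $f$ is an orlike gate applied to terms $T_1,T_2,\dots$ of width at most $w$. Consider the decision tree that scans the terms in order, with a counter starting at zero.
\begin{itemize}
\item If $\pi$ and the answers so far make some literal of the term false, skip the term.
\item Otherwise \emph{visit} the term: query every unqueried $z_b$ for which the term has a free variable in $b$. This determines the term. If it is true, increment the counter.
\item Stop when the counter reaches $\kappa$ or the terms run out.
\end{itemize}
When the tree stops, either $\kappa$ terms are true or all terms are known. So it computes $f|_\pi$. A visit that makes no query is a visit to a true term, so there are at most $\kappa$ such visits on any path.

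Suppose $\dt(f|_\pi)\ge s$. Choose a path with at least $s$ queries, and end it with the first visit that brings the total to $s$ or more. Let $T_{j_1},\dots,T_{j_v}$ be the terms visited, and let $B_i$ be the set of blocks queried in the $i$th visit.

Define a set of marks $\Delta_i\subseteq\pi$ as follows. For each free variable $y$ of $T_{j_i}$ that lies in a block $b\in B_i$, include $u_y$ if $y$ occurs positively, and include $a_b$ if it occurs negatively. Let $\Delta=\bigcup_i\Delta_i$ and $R=|\Delta|$. Every queried block contributes a mark, so $R\ge s$ and $v\le R+\kappa$.

We encode $\pi$ by $\pi^*=\pi\setminus\Delta$ and an advice string. For each visit in turn, the advice has one entry for each mark in $\Delta_i$, followed by a separator. An entry gives the position in $T_{j_i}$ of a literal that contributed the mark, and the answer received for its block.

\begin{claim}
The set $\pi^*$ and the advice determine $\pi$.
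\end{claim}

\begin{proof}
Put $j_0=0$, and suppose we have recovered the first $i-1$ visits. Restore their marks to $\pi^*$ and substitute their answers, obtaining a partial assignment $\sigma$. Removing marks of $\Delta$ affects only free variables. Hence $\sigma$ extends the partial assignment known to the tree just before its $i$th visit, and every term with index strictly between $j_{i-1}$ and $j_i$ has a false literal under $\sigma$.

On the other hand, $\sigma$ makes every literal of $T_{j_i}$ true. The literals that were determined before the visit are true, because the term was not skipped. The remaining literals are on free variables in blocks of $B_i$, and removing $\Delta_i$ makes them true.

So $j_i$ is the first index after $j_{i-1}$ whose literals are all true under $\sigma$. The advice now gives $\Delta_i$ and the answers of the $i$th visit. Continuing in this way recovers $\Delta$.
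\end{proof}

For a given $R$, there are at most $2^{2R+\kappa+1}$ patterns of entries and separators, and each entry has $2w$ possible values. The probability of $\pi$ is $(\theta/(1-\theta))^R\le(2\theta)^R$ times that of $\pi^*$. Therefore
\[
\Pr[\dt(f|_\pi)\ge s]\le\sum_{R\ge s}2^{\kappa+1}(16\theta w)^R\le2^{\kappa+2-s}.\qedhere
\]
\end{proof}

We now define the puzzles. Let $M=2^{3n}$. Consider the read-once formula with $d+1$ alternating levels of gates, each of fan-in $M$, and an $\cc{OR}$ at the root. Let $F_1,\dots,F_M$ be the children of the root. An input is \emph{empty} if no $F_a$ is true. It is \emph{odd} (or \emph{even}) if exactly one $F_a$ is true and $a$ is odd (or even).

\begin{thm}\label{thm:base}
Let $n$ be sufficiently large in terms of $d$, let $t\le2^{n/2}$, and let $N=2^n$. There is a $(4t,2^{-t})$-stable random star $(A_0,\dots,A_N)$ in which $A_0$ is empty and, for $i\ge1$, $A_i$ is odd or even according to the parity of $i$.
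\end{thm}

\begin{proof}
Put $\theta=2^{-n}$ and $w=4t$, so that $32\theta w\le1$. Number the levels of the formula from $0$ (the inputs) to $d+1$ (the root). We perform rounds $j=1,\dots,d$. Before round $j$, some nodes at level $j-1$ are \emph{live}, and each live node carries a variable. Initially all inputs are live.

In round $j$, group the live nodes into blocks according to their parent. If level $j$ consists of $\cc{AND}$ gates, apply a fresh random substitution $\pi$. If it consists of $\cc{OR}$ gates, do the same with the constants 0 and 1 exchanged. A node $b$ at level $j$ becomes live, with variable $z_b$, if $a_b\in\pi$.

Say that the construction \emph{fails} if one of the following occurs:
\begin{itemize}
\item a node at one of the levels $2,\dots,d$ has fewer than $\theta M/2$ live children;
\item some block has no variable $y$ with $u_y\in\pi$;
\item the root has fewer than $N/2$ live children of some parity.
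\end{itemize}
We have $\theta M=2^{2n}$ and $\theta^2M/2=2^{n-1}$. By Chernoff bounds and a union bound over the nodes, failure has probability at most $2^{O(dn)}\exp(-2^{n-1})\le2^{-t-1}$. In that case, output any fixed star with the required pattern of empty, odd, and even inputs.

Otherwise, induction on $j$ shows the following after round $j$. Each live gate at level $j$ computes its own variable. Each other gate at that level is 0 if it is an $\cc{AND}$, and 1 if it is an $\cc{OR}$, so it has no effect on its parent. Thus after round $d$ we have $F_a=z_a$ for live $a$, and $F_a=0$ for all other $a$. Choose distinct live indices $a_1,\dots,a_N$ with $a_i\equiv i\pmod2$. Let $A_0$ be the input given by $z=0$, and let $A_i$ be the input given by setting only $z_{a_i}$ to 1.

For stability, fix $C\in\calQ_d(t)$. Its inputs are decision trees of depth at most $w$, and substitutions do not increase decision tree depth. Suppose all gates of $C$ of height below $j$ have decision tree depth at most $w$ before round $j$. By Lemma~\ref{lem:block}, or its dual obtained by negating all variables, a gate of height $j$ has decision tree depth at most $w$ after that round, except with probability $2^{t+2-w}$.

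There are at most $2^t$ gates. So, except with probability $2^{2-2t}\le2^{-t-1}$, the circuit ends as a decision tree of depth at most $w$ in $z$. It can then flip at $i$ only if it queries $z_{a_i}$ on the all-zero path. This happens for at most $w=4t$ indices.
\end{proof}

\subsection{Sparse Vectors}

For a list $h$ of Boolean functions, define
\[
\capd{h}_s(Y)=\begin{cases}\{j:h_j(Y)=1\}&\text{if this set has fewer than $s$ elements},\\ \bot&\text{otherwise.}\end{cases}
\]
Every Boolean function of $\capd{h}_s$ is a single orlike $\G(s)$ gate applied to $h$.

\begin{lem}[Sparse Vector Lemma]\label{lem:sparse}
For every $D$ there is a constant $a_0$ such that the following holds for all $s\ge2$. Let $h$ be a list of at most $2^s$ functions in $\calG(D,s)$. Let $V_1,\dots,V_N$ be fixed vectors such that each coordinate is nonzero in at most $s$ of them. With probability at least $1-2^{-s}$ over a uniform $Y$,
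\[
\capd{h}_s(Y\oplus V_i)=\capd{h}_s(Y)
\]
for all but at most $s^{a_0}$ indices $i$.
\end{lem}

\begin{proof}
The function $\capd{h}_s$ takes at most $(2^s+1)^{s-1}+1$ values, so we can encode its value with $2s^2$ bits. Let $g$ compute one of these bits. It has a circuit of $\G(s)$ gates of depth $D+1$ and size at most $2^{2s+1}$.

For each $Y$, define a function of $u\in\bits^N$ by
\[
g_Y(u)=g\Big(Y\oplus\bigoplus_{i}u_iV_i\Big).
\]
Each coordinate of the argument depends on at most $s$ bits of $u$, so it and its negation are $\G(s)$ gates. Hence $g_Y\in\calG(D+2,4s)$. By Corollary~\ref{cor:sens}, the sensitivity of $g_Y$ at a uniform $u$ exceeds $(640s)^{D+3}$ with probability at most $2^{-4s}$.

The sensitivity of $g_Y$ at $u$ equals the sensitivity of $g_{Y'}$ at $0$, where $Y'=Y\oplus\bigoplus_iu_iV_i$. If $Y$ is uniform, so is $Y'$. The same tail bound therefore holds for the sensitivity of $g_Y$ at $0$, over a uniform $Y$. This sensitivity is the number of $i$ with $g(Y\oplus V_i)\ne g(Y)$.

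A union bound over the $2s^2$ bits gives failure probability at most $2s^22^{-4s}\le2^{-s}$. Otherwise there are at most $2s^2(640s)^{D+3}$ exceptional indices, which is at most $s^{a_0}$ for a suitable $a_0$.
\end{proof}

\subsection{Extending a Star}

\begin{lem}[Extension Lemma]\label{lem:ext}
There is an integer $a=a(d)\ge2$ with the following property. Let $X=(X_0,\dots,X_N)$ be an $(r,\delta)$-stable random star, where $r\ge4t$ and $N\le2^t$. Let $C_1,\dots,C_J\in\calQ_d(t)$. For each $j$, let $R_j^0,R_j^1$ be uniform strings of equal length, with all these strings independent of each other and of $X$. Then the star with entries
\[
X_i'=\big(X_i,\,R_1^{C_1(X_i)},\dots,R_J^{C_J(X_i)}\big)
\]
is $\big(r^a,\,(J+1)\delta+2^{-r}\big)$-stable.
\end{lem}

\begin{proof}
Write $X_i'=(X_i,Y_i)$ and $Y=Y_0$. Let $V$ be the concatenation of the strings $R_j^0\oplus R_j^1$. For every fixed $X$, the pair $(Y,V)$ is uniform. Hence $Y$ is uniform and independent of $(X,V)$.

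We have $Y_i=Y\oplus V_i$, where $V_i$ agrees with $V$ on the regions $j$ for which $C_j$ flips at $i$, and is zero elsewhere. The vectors $V_i$ are determined by $(X,V)$.

Fix $C\in\calQ_d(t)$. Define a list $h$ of functions, depending on $X$, by
\[
h_0(y)=C(X_0,y),\qquad h_i(y)=C(X_i,y)\oplus C(X_0,y)\quad(1\le i\le N).
\]
Put $s=r+2$. By \eqref{eq:QinG}, these functions lie in $\calG(d+3,s)$. We exclude three events.
\begin{enumerate}
\item \emph{Some $C_j$ flips at more than $r$ indices.} This has probability at most $J\delta$. If it does not occur, each coordinate is nonzero in at most $r$ of the $V_i$.
\item \emph{More than $r$ of $h_1(Y),\dots,h_N(Y)$ are one.} For each fixed $y$, the function $C(\cdot,y)$ is in $\calQ_d(t)$. Since $Y$ is independent of $X$, stability bounds the probability by $\delta$. If this event does not occur, then $\capd{h}_s(Y)\ne\bot$.
\item \emph{The first event does not occur, but $\capd{h}_s(Y\oplus V_i)\ne\capd{h}_s(Y)$ for more than $s^{a_0}$ indices.} Conditioning on $(X,V)$ and applying Lemma~\ref{lem:sparse} bounds the probability by $2^{-r}$.
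\end{enumerate}
Suppose none of these occurs. For all but $r+s^{a_0}$ indices $i\ge1$, we have both $h_i(Y)=0$ and $\capd{h}_s(Y_i)=\capd{h}_s(Y)\ne\bot$. The latter says that the whole list $h$ takes the same values at $Y_i$ and at $Y$. For such $i$,
\[
C(X_i,Y_i)=h_i(Y_i)\oplus h_0(Y_i)=h_i(Y)\oplus h_0(Y)=C(X_0,Y).
\]
Finally, $r+(r+2)^{a_0}\le r^a$ for a suitable $a$ depending only on $d$.
\end{proof}

\section{Application to $\BQP$ and the Polynomial Hierarchy}

Fix $k$ and $c$.

\subsection{The Oracle}

The oracle is zero outside the following disjoint regions, whose addresses are computable in polynomial time.

\paragraph{Puzzles.} For each $b\in\{1,2\}$, $d\ge k$, and $n\ge1$, a region called \emph{puzzle $(b,d,n)$} holds an input to the formula of Theorem~\ref{thm:base}. Its addresses all have the same length, which is greater than $n$ and is $O(dn)$.

\paragraph{Code.} For each string $q$ of length $\ell\ge1$, a region holds $\ell^6$ \emph{segments}, each a string in $\{\pm1\}^{2m}$ with $m=2^{\ell^2}$. Its addresses have length greater than $\ell^2$ and polynomial in $\ell$.

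A pair $(R_q^0,R_q^1)$ of possible contents for this region is \emph{valid} if the average of $\Phi$ over the segments is at most $\eta_m/8$ in $R_q^0$ and at least $3\eta_m/8$ in $R_q^1$. Valid pairs exist for every $q$, because $\Phi$ has mean 0 under the uniform distribution and mean at least $\eta_m/2$ under $\calF_m$.

\medskip
Given all puzzles and a pair for every $q$, define $O$ by the rule
\begin{equation}\label{eq:rule}
\text{the region of $q$ holds }R_q^{\,C_q^k(O)}.
\end{equation}
The circuit $C_q^k$ can read the region of $q'$ only if $|q'|^2<|q|$. So the rule defines $O$ by induction on $|q|$.

\begin{lem}\label{lem:upper}
If all pairs are valid, then $\Gamma_k^O\subseteq\BQP^O$.
\end{lem}

\begin{proof}
Given $q$ of length $\ell$, run the Forrelation test $O(\eta_m^{-2})=O(\ell^4)$ times on each segment of its region. With high probability this estimates the average of $\Phi$ to within $\eta_m/16$, which determines $C_q^k(O)$. Hence $K_k^O\in\BQP^O$.
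\end{proof}

\subsection{One Stage of the Construction}

A \emph{commitment up to length $T$} is a choice of all puzzles with address length at most $T$, and of a valid pair for every $q$ with $|q|\le T$. It determines $O$ and every $K_d^O$ on strings of length at most $T$.

\begin{thm}\label{thm:stage}
For every $d\ge k$ there is an $\eps>0$ such that the following holds for all sufficiently large $n$, with $N=2^n$ and some $T$ satisfying $n^{n^\eps}\le T\le2^{\sqrt n}$. For $b\in\{1,2\}$, every commitment up to length $n$ has extensions $O_0,\dots,O_N$ up to length $T$ such that:
\begin{enumerate}
\item Puzzle $(b,d,n)$ is empty in $O_0$, and is odd or even in $O_i$ according to the parity of $i\ge1$. All other newly chosen puzzles are even.
\item For each string $z$ of length at most $T$, each of the bits $O_i(z)$ and $K_d^{O_i}(z)$ differs from its value at $i=0$ for at most $2^{\sqrt n}$ indices $i$.
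\end{enumerate}
\end{thm}

\begin{proof}
Let $a$ be the constant of Lemma~\ref{lem:ext}, and set
\[
\eps=\frac1{3(c+\log a)},\qquad L=\lceil\eps\log n\rceil,\qquad T=n^{2^L},\qquad t=T^3\kappa(T),\qquad r_j=(4t)^{a^j}.
\]
Then $T\ge n^{n^\eps}$ and $\log t=O((n^\eps\log n)^c)$. Also $a^L\le a\cdot n^{\eps\log a}$. Thus $\log r_L=O(n^{1/3}\log^cn)$, and for large $n$,
\[
T\le t\le r_L\le2^{\sqrt n}.
\]
By \eqref{eq:Cq}, the circuits $C_q^k$ and $C_q^d$ lie in $\calQ_d(t)$ for all $|q|\le T$.

Fix every new puzzle other than $(b,d,n)$ to an even input. The code regions with $|q|\le n$ are already determined by the given commitment. We treat all these bits as constants. Split the remaining queries into layers
\[
Q_j=\{q:n^{2^{j-1}}<|q|\le n^{2^j}\}\qquad(1\le j\le L).
\]
For $q\in Q_j$, the only nonconstant bits read by $C_q^k$ belong to puzzle $(b,d,n)$ or to the code regions of $Q_1,\dots,Q_{j-1}$.

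Sample $(A_0,\dots,A_N)$ from Theorem~\ref{thm:base}. Independently, sample a pair $(R_q^0,R_q^1)$ for every $q$ in these layers, in one of the two ways described below. Let $O_i$ be given by \eqref{eq:rule}, with $A_i$ as puzzle $(b,d,n)$. The same pairs are used for all $i$.

Let $\calD$ consist of the single oracle bits at lengths at most $T$ and the circuits $C_q^d$ with $|q|\le T$. Then $\calD\subseteq\calQ_d(t)$ and $|\calD|\le2^{T+2}$. Let $\mathsf{Bad}$ be the event that some member of $\calD$ flips at more than $r_L$ indices of $(O_0,\dots,O_N)$.

\begin{claim}\label{claim:ideal}
If all $R_q^0$ and $R_q^1$ are independent and uniform, then $\Pr[\mathsf{Bad}]=o(1)$.
\end{claim}

\begin{proof}
Let $X^{(j)}$ be the star consisting of the puzzle and the code regions of $Q_1,\dots,Q_j$. The star $X^{(0)}$ is $(r_0,2^{-t})$-stable. We obtain $X^{(j)}$ from $X^{(j-1)}$ exactly as in Lemma~\ref{lem:ext}, using the at most $2^{T+1}-2$ circuits $C_q^k$ with $q\in Q_j$. By induction, $X^{(j)}$ is $(r_j,2^{(T+1)j-t})$-stable. A union bound over $\calD$ gives
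\[
\Pr[\mathsf{Bad}]\le2^{T+2+(T+1)L-t}=o(1),
\]
since $t\ge T^3$ and $L\le T$.
\end{proof}

\begin{claim}\label{claim:real}
If instead the segments of each $R_q^1$ are drawn independently from $\calF_m$, where $m=2^{|q|^2}$, then still $\Pr[\mathsf{Bad}]=o(1)$.
\end{claim}

\begin{proof}
Fix $(A_0,\dots,A_N)$. We compute the indicator of $\mathsf{Bad}$ by a circuit whose inputs are the bits of all the pairs.

For each $i$, compute the code of $O_i$ one layer at a time. By \eqref{eq:QinG}, each value $C_q^k(O_i)$ costs depth $d+2$ and size $2^{3t}$ on top of the earlier layers. Each bit of the region of $q$, and its negation, is then one further gate of fan-in three. Next, evaluate every member of $\calD$ on every $O_i$ and compare the result with its value on $O_0$. A $\G(r_L+1)$ gate tests whether that member flips more than $r_L$ times. Finally, take the $\cc{OR}$ over $\calD$.

Each $O_i$ has at most $2^{O(T^2)}\le2^t$ code bits in these layers. So the circuit has size at most $2^{4t}$, and its depth is $D=O(dL)=O(\log n)$. It lies in $\calG(D,r_L+1)$, as do all its restrictions. By Corollary~\ref{cor:sens}, every restriction satisfies
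\[
L_{1,2}\le(160(r_L+1))^{2D+2}=2^{O(\sqrt n\log n)}\le2^n.
\]
Now change the segments from uniform to forrelated one at a time. At each step, condition on all other segments and apply Theorem~\ref{thm:forr}. The probability of $\mathsf{Bad}$ changes in total by at most
\[
\sum_{\ell>n}2^\ell\cdot\ell^6\cdot2^n\cdot2^{-\ell^2/2}=o(1).
\]
This holds for every $(A_0,\dots,A_N)$, so the claim follows from Claim~\ref{claim:ideal}.
\end{proof}

In the experiment of Claim~\ref{claim:real}, Hoeffding's inequality shows that the pair for a query of length $\ell$ is invalid with probability at most $2\exp(-\ell^6\eta_m^2/128)=\exp(-\Omega(\ell^2))$. The sum over all queries of length greater than $n$ is $o(1)$. Hence there is an outcome in which all pairs are valid and $\mathsf{Bad}$ does not occur. It gives the required extensions.
\end{proof}

\subsection{Diagonalization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
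Let $\mathcal L_{b,d}$ be the set of strings $1^n$ such that $F_a$ is true for some odd $a$ in puzzle $(b,d,n)$. This language is in $\Sigma_{d+1}^O$. We will ensure that every puzzle with $b=1$ is odd or even. The complement of $\mathcal L_{1,d}$ is then defined in the same way with even $a$, so $\mathcal L_{1,d}\in\Sigma_{d+1}^O\cap\Pi_{d+1}^O$. For the second item we use the complement of $\mathcal L_{2,d}$, which is in $\Pi_{d+1}^O$.

List all triples $(b,d,\mathcal A)$, where $d\ge k$ and $\mathcal A$ is a quantum algorithm (if $b=1$) or verifier (if $b=2$) running in time $O(2^{n^\eps})$. Here $\eps$ is given by Theorem~\ref{thm:stage} for this $d$. We handle the triples in order.

For the current triple, choose $n$ larger than the current commitment length, large enough for Theorem~\ref{thm:stage}, and large enough that $\mathcal A$ runs in time at most $n^{n^\eps}\le T$ on $1^n$. Extend the commitment to length $n$ with even puzzles and valid pairs, and apply the theorem.

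The computation of $\mathcal A$ on $1^n$ reads $O$ and $K_d^O$ only at lengths at most $T$. Apply Lemma~\ref{lem:bbbv} separately to the odd indices and the positive even indices. For any fixed initial state, each of these two sets contains an $i$ whose acceptance probability differs from that on $O_0$ by at most
\[
4T\sqrt{2^{\sqrt n}/(N/2)}<1/10,
\]
provided $n$ is large.

If $b=1$, this gives an odd $i$ and a positive even $i'$ whose acceptance probabilities differ by less than $1/5$. The correct answers on $O_i$ and $O_{i'}$ are different, so $\mathcal A$ fails to have error at most $1/3$ on one of them. Commit to that one.

If $b=2$, then $1^n$ is in the complement of $\mathcal L_{2,d}$ under $O_0$. If no witness is accepted with probability at least $2/3$ there, commit to $O_0$. Otherwise fix such a witness. For some odd $i$, it is accepted with probability greater than $1/3$ under $O_i$, where $1^n$ is not in the complement. Commit to $O_i$.

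Later stages do not change $O$ or $K_d^O$ at lengths at most $T$. So the limiting oracle defeats every triple. All puzzles with $b=1$ are odd or even and all pairs are valid, and Lemma~\ref{lem:upper} gives $\Gamma_k^O\subseteq\BQP^O$.
\end{proof}

\section{Open Problems}

\begin{itemize}
\item Our puzzles are chosen by diagonalization. Does $\Sigma_{k+1}\not\subseteq\BQP$ hold with probability 1 if they are replaced by a uniformly random oracle, as in the construction suggested in \cite{AIK22}? We do not prove this. Lemma~\ref{lem:ext} applies to any stable star, and the projections of \cite{HRST17} may provide a suitable one.
\item Can the lower bound be raised from $2^{n^\eps}$ to $2^{\Omega(n)}$ for the same languages? Each use of the extension lemma raises the number of flips to a constant power, which limits the number of layers we can handle.
\item Is there an oracle with $\NP\subseteq\cc{EQP}$ and $\PH\not\subseteq\cc{EQP}$? Our decoder estimates $\Phi$ by sampling, so it is not exact.
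\end{itemize}

\appendix
\section{Deferred Proofs}

\subsection{Proof of Corollary~\ref{cor:sens}}\label{apx:cor}

Put $w=4t$ and $p=(40w)^{-D}$. Sample $\rho\sim R_p$ as a composition of $D$ restrictions from $R_{1/(40w)}$. Suppose the inputs of a gate have decision tree depth at most $w$. By Lemma~\ref{lem:collapse} and Theorem~\ref{thm:kumar}, the gate has decision tree depth less than $w$ after the next restriction, except with probability $2^{t-w}$. A union bound over the gates, taken in order of height, gives
\begin{equation}\label{eq:dt}
\Pr_{\rho\sim R_p}[\dt(f|_\rho)\ge w]\le2^{-2t}.
\end{equation}

For the first item, sample $\rho$ by choosing a uniform $x$ and freeing each coordinate with probability $p$. Suppose $f$ has sensitivity at least $4w/p$ at $x$. By Chebyshev's inequality, at least $w$ sensitive coordinates are freed with probability at least $1/2$, and then $\dt(f|_\rho)\ge w$. So such $x$ have probability at most $2\cdot2^{-2t}\le2^{-t}$. Finally, $4w/p\le(160t)^{D+1}$.

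For the second item, we have $\E_\rho[\widehat{f|_\rho}(S)]=p^{|S|}\widehat f(S)$, and so $p^2L_{1,2}(f)\le\E_\rho[L_{1,2}(f|_\rho)]$. The indicator of a leaf at depth $e$ has $L_{1,2}=2^{-e}\binom e2$, and the numbers $2^{-e}$ sum to 1 over the leaves of a tree. Hence a tree of depth at most $w$ has $L_{1,2}\le w^2$. Since $f$ depends on at most $2^t$ variables, every restriction has $L_{1,2}\le2^{2t}$. By \eqref{eq:dt},
\[
L_{1,2}(f)\le p^{-2}(w^2+1)\le(160t)^{2D+2}.\tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:forr}}\label{apx:forr}

We follow \cite{Wu22}. Let $W$ be a standard Brownian motion in $\mathbb R^m$, and put $Z_s=(W_s,HW_s)$. Let $\tau$ be the minimum of $\eta_m$ and the first time that some coordinate of $Z$ has absolute value $1/2$. To sample $\calF_m$, round the coordinates of $Z_\tau$ independently to $\pm1$, preserving their means.

Extend $f$ multilinearly, so that $\E_{\calF_m}[f]=\E[f(Z_\tau)]$ and the uniform expectation is $f(0)$. Each half of $Z$ has uncorrelated coordinates, and $f$ has no pure second derivatives. Dynkin's formula therefore gives
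\begin{equation}\label{eq:dynkin}
\E[f(Z_\tau)]-f(0)=\E\int_0^\tau\sum_{i,j}H_{ij}\,\partial_{x_i}\partial_{y_j}f(Z_s)\,ds.
\end{equation}

For $f=\Phi$ the integrand is 1, so $\E_{\calF_m}[\Phi]=\E[\tau]$. Each coordinate of $Z$ is a standard Brownian motion. By the reflection principle, $\Pr[\tau<\eta_m]\le2m\cdot2e^{-1/(8\eta_m)}=1/2$. This proves the first item.

For the second, fix $z\in[-1/2,1/2]^{2m}$. Let $\rho$ leave each coordinate $i$ free with probability $1/2$, and fix it to $\pm1$ with probability $(1\pm2z_i)/4$, independently. Then $\E_\rho[f|_\rho(v)]=f(z+v/2)$. Differentiating at $v=0$ gives $\partial_i\partial_jf(z)=4\,\E_\rho[\widehat{f|_\rho}(\{i,j\})]$ for $i\ne j$. The integrand in \eqref{eq:dynkin} is thus at most $4\lambda/\sqrt m$ in absolute value. Since $\tau\le\eta_m\le1/4$, the second item follows. \qed

\end{document}
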